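\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\G}{\Gamma}
\newcommand{\w}{\widetilde}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The Muskat problem for Reifenberg flat interfaces]{The Muskat problem with surface tension for Reifenberg flat interfaces}
\author{Claude}
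\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two fluids in a porous medium which are separated from each other, and from air, by moving interfaces with surface tension. For arbitrary viscosities and densities, and in every dimension, the problem is shown to be well-posed when the initial interfaces are Reifenberg flat with a small constant. They need not be graphs and may have infinite area. For graphs this covers all data in the small Zygmund space, hence all data in $C^1$ or in the critical Sobolev space, with no bound on size or slope. In two dimensions the resulting range of Besov spaces is optimal, because certain Lipschitz graphs overturn instantly.
\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem describes two immiscible fluids which move through a porous medium according to Darcy's law. Escher, Matioc, and Matioc \cite{EMM} studied a periodic version with two moving boundaries, one between the fluids and one between the upper fluid and air. With surface tension at both interfaces, \cite[Theorem 2.1]{EMM} provides classical solutions when the initial interfaces are graphs of small functions in $h^{4+\alpha}$. Large regular data were then treated by Escher, Matioc, and Walker \cite{EMW}.

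Later work, mostly on a single interface $y=f(t,x)$, $x\in\R^n$, has approached the spaces which are invariant under the scaling $f\mapsto \ell^{-1}f(\ell^3t,\ell x)$. Among them are $C^1$, $H^{1+n/2}$, and the Zygmund space $B^1_{\infty,\infty}$, which contains the others. Subcritical Sobolev data are covered in \cite{Ng,MM}, and self-similar solutions are constructed in \cite{AP,WY}. The results closest to ours are due to Chen, Hu, and Nguyen. For equal viscosities and $n=1$ they admit in \cite{CHN1} Lipschitz data whose $B^1_{\infty,\infty}$-distance to the smooth functions is small compared with a negative power of the Lipschitz norm. For different viscosities they require in \cite{CHN2} a logarithmic modulus of continuity for $\nabla f$, which stays short of the critical spaces. For critical results without surface tension we refer to \cite{AN,AMW}.

In this paper we solve the problem of \cite{EMM}, for all viscosities and in all dimensions, under one geometric assumption: in each small ball centred on an initial interface, the region bounded by that interface is close to a half-space. The half-space may rotate without bound as the radius decreases. For graphs, this removes both the logarithm of \cite{CHN2} and the Lipschitz bound of \cite{CHN1}. It is natural to ask whether all Lipschitz graphs can be admitted as well. Within the class of graphs the answer is negative, since a steep graph with one corner may overturn at once.

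We write the solution at time $t$ as a normal graph over a smoothing of the initial interfaces at the scale $t^{1/3}$. At this scale the problem is a small perturbation of a linear one. The larger scales are controlled by a Morrey estimate for the velocity, which tolerates the rotation of the half-spaces. Smoothing Reifenberg sets \cite{Re} scale by scale in order to start a geometric flow is the approach of Hershkovits \cite{He} to the mean curvature flow, which, unlike our problem, is local and has a comparison principle. Scale invariant time weights are used as in \cite{KL,CHN1}, and the Morrey estimate follows the compactness method of \cite{BW}.

Section 2 contains the model and the main results. In Section 3 we derive an evolution equation and prove Theorem \ref{T:1}. Graphs are treated in Section 4 and overturning in Section 5. The elliptic estimates are proved in the Appendix.

\section{The mathematical model and the main results}

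Let $n\geq1$, $\s:=\R/2\pi\mathbb Z$, and denote points of $\s^n\times\R$ by $X=(x,y)$. A \emph{configuration} is a pair $E=(E_1,E_2)$ of open subsets of $\s^n\times\R$ such that $[y\leq-1]\subset E_1$, $\overline{E_1}\subset E_2$, and $y$ is bounded above on $E_2$. The fluids occupy
\[
\Omega_-:=E_1\cap[y>-1]\qquad\text{and}\qquad \Omega_+:=E_2\setminus\overline{E_1}.
\]
We set $\G_i:=\p E_i$, $\G:=\G_1\cup\G_2$, and $\G_{-1}:=[y=-1]$. If $\G_i$ is regular, $\nu$ is the outer unit normal of $E_i$, $\kappa:=-\dv_\G\nu$ is the curvature, and $V$ is the normal velocity. The problem reads
\begin{equation}\label{eq:S}
\left\{\begin{array}{rcll}
\Delta u_\pm&=&0&\text{in }\Omega_\pm,\\[.5ex]
u_-&=&b&\text{on }\G_{-1},\\[.5ex]
u_+-u_-&=&g(\rho_+-\rho_-)y+\gamma_w\kappa&\text{on }\G_1,\\[.5ex]
u_+&=&g\rho_+y-\gamma_d\kappa&\text{on }\G_2,\\[.5ex]
V&=&-k\mu_\pm^{-1}\p_\nu u_\pm&\text{on }\G_1,\\[.5ex]
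V&=&-k\mu_+^{-1}\p_\nu u_+&\text{on }\G_2,\\[.5ex]
E(0)&=&E^0.
\end{array}\right.
\end{equation}
The permeability $k$, the viscosities $\mu_\pm$, and the surface tension coefficients $\gamma_w,\gamma_d$ are positive. The gravity $g$ and the densities $\rho_\pm$ are nonnegative, and $b\in C([0,\infty),H^{1/2}(\s^n))$ is given. Each element of
\[
\U:=\{Z=(f,h)\in C(\s^n)^2\,:\,-1<f<1+h\}
\]
is identified with the configuration $([y<f],[y<1+h])$. For such configurations and $n=1$, \eqref{eq:S} is the system of \cite{EMM}.

We write $E^j\to E$ if $\G_i^j\to\G_i$ in the Hausdorff distance $d_H$ and $|E_i^j\triangle E_i|\to0$ for $i=1,2$. A family $(E(t))_{0\leq t\leq T}$ is a \emph{classical solution} if:
\begin{itemize}
\item near each boundary point at a positive time, $E_i(t)$ is in rotated coordinates the subgraph of a function in $C(J,C^4)\cap C^1(J,C^1)$, with $J$ a time interval;
\item \eqref{eq:S} holds for $t>0$ with $u_\pm(t)\in H^1(\Omega_\pm(t))$, and $E(t)\to E^0$ as $t\to0$.
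\end{itemize}

Let $\e,R\in(0,1/4]$. A configuration is \emph{$(\e,R)$-flat} if $\G_{-1},\G_1,\G_2$ have mutual distances at least $4R$, $E_2\subset[y<1/R]$, and for all $X\in\G_i$, $i=1,2$, and $0<\ell\leq R$ there is a unit vector $\nu=\nu(X,\ell)$ with
\begin{equation}\label{eq:flat}
B_\ell(X)\cap\big(E_i\triangle\{Y:(Y-X)\cdot\nu<0\}\big)\subset\{Y:|(Y-X)\cdot\nu|\leq\e\ell\}.
\end{equation}
Our first main result is the following.

\begin{thm}\label{T:1}
There are $0<\e_0<\e_1$, depending only on $n,k,\mu_\pm,\gamma_w,\gamma_d$, with the following property. Call a classical solution a \emph{Reifenberg solution} if, for some $R'>0$, it is $(\e_1,R')$-flat at all small positive times. For every $R$ there is $T>0$ such that, for all $(\e_0,R)$-flat $E^0$:
\begin{itemize}
\item[$(i)$] Problem \eqref{eq:S} has a Reifenberg solution on $[0,T]$. For $t>0$ its interfaces are of class $C^\infty$, and
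\[
d_H(\G_i(t),\G_i^0)\leq t^{1/3},\qquad |\nabla_\G\nu|\leq t^{-1/3}.
\]
\item[$(ii)$] Every Reifenberg solution starting from $E^0$ agrees with it as long as both exist.
\item[$(iii)$] If $(\e_0,R)$-flat initial configurations converge to $E^0$, the interfaces of their solutions converge to $\G(t)$ in every $C^m$, locally uniformly in $t\in(0,T]$.
\end{itemize}
\end{thm}

\begin{rem}
The theorem applies to all configurations with $C^1$ interfaces, of any topology, and to corners with angle close to $\pi$. It also applies to von Koch curves with a small angle, whose Hausdorff dimension exceeds one. A solution can be continued as long as it stays $(\e_0,R)$-flat for some fixed $R$. The same proof, with $H^1/\R$ in place of $H^1_0$, treats one interface between two impermeable horizontal walls.
\end{rem}

To state the result for graphs we set
\[
[Z]_R:=\sup_{x\in\s^n,\ 0<|z|\leq R}\frac{|Z(x+z)+Z(x-z)-2Z(x)|}{|z|},\qquad [Z]_0:=\lim_{R\to0}[Z]_R.
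\]
The Zygmund space $B^1_{\infty,\infty}(\s^n)$ carries the norm $\|\cdot\|_\infty+[\,\cdot\,]_1$. The closure of the smooth functions in it is the small Zygmund space $h^1_*(\s^n)$, on which $[\,\cdot\,]_0$ vanishes. It contains $C^1$, $H^{1+n/2}$, and $B^{1+n/p}_{p,q}$ for $q<\infty$.

\begin{thm}\label{T:2}
There is $\e_2>0$, depending only on $n,k,\mu_\pm,\gamma_w,\gamma_d$, such that:
\begin{itemize}
\item[$(i)$] Theorem \ref{T:1} applies to every $Z_0\in\U$ with $[Z_0]_0<\e_2$. On some interval $[0,T]$ the solution is given by a function $Z\in C([0,T],\U)$, and $Z(t)$ is smooth for $t>0$.
\item[$(ii)$] Let $\E:=C^1(\s^n)^2$, or let $n=1$ and $\E:=h^1_*(\s)^2$. For each point of $\U\cap\E$ there are a neighbourhood $\cO$ in $\E$ and $T>0$ such that \eqref{eq:S} has, for all $Z_0\in\cO$, exactly one classical solution $Z\in C([0,T],\U\cap\E)$. The map $\cO\ni Z_0\mapsto Z\in C([0,T],\E)$ is continuous.
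\end{itemize}
\end{thm}

The condition on $[Z_0]_0$ cannot be dropped. We call $\G_1$ \emph{overturned} if the vertical component of $\nu$ is negative at one of its points. In this case $E_1$ is not a subgraph.

\begin{thm}\label{T:3}
Let $n=1$.
\begin{itemize}
\item[$(i)$] There is a Lipschitz function $f_0$, smooth except for one corner and with $f_0'$ of bounded variation, such that Theorem \ref{T:1} applies to $(f_0,0)\in\U$ and $\G_1(t)$ is overturned for all small $t>0$.
\item[$(ii)$] There are smooth data $(f_j,0)\in\U$ whose solutions are overturned at times $t_j\to0$, although $(f_j)$ is bounded in $C^1(\s)$ and tends to zero in every $B^\beta_{p,q}(\s)$ with $\beta<1+1/p$.
\end{itemize}
\end{thm}

The function in $(i)$ lies in $B^{1+1/p}_{p,\infty}(\s)$ for all $p$. The three theorems therefore yield:

\begin{cor}
Let $n=1$ and $1\leq p,q\leq\infty$. Every $Z_0\in\U\cap B^\beta_{p,q}(\s)^2$ has a local Reifenberg solution consisting of graphs if and only if either $\beta>1+1/p$, or $\beta=1+1/p$ and $q<\infty$.
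\end{cor}

Uniqueness is not claimed outside the class of Reifenberg solutions, and we prove persistence of the initial regularity only in the spaces $\E$. Theorem \ref{T:3} $(ii)$ concerns smooth solutions and does not depend on this choice of class.

\section{The evolution equation}

Fix a noninteger $s>0$. Constants $C$ depend only on $n,s,k,\mu_\pm,\gamma_w,\gamma_d$. Further dependences are shown by subscripts, and $C_R$ may also depend on $g$ and $\rho_\pm$.

In Section 4 we must use that steep parts of a graph are especially flat, so we carry a weight along. Let $E^0$ be $(\e,R)$-flat, and assume that \eqref{eq:flat} holds with $\e\lambda(X,\ell)$ in place of $\e$. Here $\lambda:\G^0\times(0,R]\to(0,1]$ satisfies
\begin{equation}\label{eq:W}
\lambda(X,R)\geq R,\qquad \lambda(X',\ell')\leq4N^\theta\lambda(X,\ell)
\end{equation}
whenever $N\geq1$, $|X-X'|\leq\min\{N\ell,2R\}$, and $\ell/N\leq\ell'\leq N\ell$. The exponent $\theta\in(0,1/16]$ is fixed in Theorem \ref{T:lin}, and no earlier constant depends on it. Note that $\lambda(X,r)\geq Rr^{1/16}/4$. For Theorem \ref{T:1} one may take $\lambda=1$.

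All assertions below are meant for sufficiently small $\e$ and for $0<r\leq r_*$. The number $r_*\leq\e R$ may depend on $\e$, $R$, $g$, $\rho_\pm$, and a local bound for $\|b(t)\|_{H^{1/2}}$, but not otherwise on $E^0$ or $\lambda$.

We write $|\varphi|_{s,r;B}$ for the $C^s$-norm of $\varphi(r\,\cdot)$ on $r^{-1}B$, and we set
\[
|\varphi|_{s,r}:=\sup_{X\in\G^0}\lambda(X,r)^{-1}|\varphi|_{s,r;B_r(X)}.
\]
In the fluids, derivatives and norms are taken phase by phase. On interfaces they are taken in the graph coordinates introduced next.

\subsection{Smoothings}
The \emph{coordinates at $(X,r)$} are Euclidean coordinates $(\xi,\zeta)\in\R^n\times\R$ with origin $X\in\G^0$ and with $\zeta$-axis $\nu(X,r)$. Let $D_\ell:=[|\xi|<\ell]$. Comparing \eqref{eq:flat} for nested balls gives
\begin{equation}\label{eq:tilt}
|\nu(X',r')-\nu(X,r)|\leq C_N\e\lambda(X,r)
\end{equation}
for $|X-X'|\leq Nr$ and $r/N\leq r'\leq Nr\leq R/2$.

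A configuration $E$ is a \emph{$\delta$-smoothing of $E^0$ at scale $r$} if $E_i\triangle E_i^0$ lies within distance $\delta r$ of $\G_i^0$ and if, for all $X\in\G_i^0$, in the coordinates at $(X,r)$,
\begin{equation}\label{eq:sm}
E_i\cap B_{4r}(X)=[\zeta<\psi(\xi)]\cap B_{4r}(X),\qquad|\psi|_{s+3,r;D_{4r}}\leq\delta r\lambda(X,r).
\end{equation}
By \eqref{eq:tilt} these graphs can be patched together. Thus, if $\delta+\e$ is small in terms of $N$, \eqref{eq:sm} holds in $B_{Nr}(X)$ with $C_N(\delta+\e)$ in place of $\delta$.

Let $\eta\in C_c^\infty(B_1)$ be a nonnegative radial mollifier with $\eta(0)>0$, and define
\[
E_i^r:=[\eta_r*\mathbf 1_{E_i^0}>1/2],\qquad S^r:=\p E_1^r\cup\p E_2^r.
\]

\begin{lemma}\label{L:ref}
$E^r$ is a $C\e$-smoothing of $E^0$ at scale $r$. Moreover, let $N\geq4$, let $\e$ be small in terms of $N$, and use the coordinates at $(X,r)$, $X\in\G_i^0$. For $r/N\leq\ell\leq r$ the set $E_i^\ell$ is in $B_{Nr}(X)$ the subgraph of a function $\psi(\ell,\cdot)$. This function is smooth in $(\ell,\xi)$, and
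\[
r^{-1}|\psi|_{j,r;D_{Nr}}+|\p_\ell\psi|_{j,r;D_{Nr}}\leq C_{j,N}\e\lambda(X,r),\qquad j\in\N.
\]
\end{lemma}
\begin{proof}
Scale to $r=1$. By \eqref{eq:flat} and \eqref{eq:tilt}, $E_i^0$ differs from $[\zeta<0]$ in $B_{3N}$ only within a slab $[|\zeta|\leq C_N\e\lambda(X,1)]$. Hence
\[
\eta_\ell*\mathbf 1_{E_i^0}=\omega(\zeta/\ell)+O(\e\lambda(X,1))\quad\text{in }B_{2N},
\]
together with all derivatives in $(\ell,\xi,\zeta)$. Here $\omega$ is a fixed smooth nonincreasing function with $\omega(0)=1/2$ and $\omega'(0)<0$. The implicit function theorem gives $\psi$ and its bounds. At distance at least $1$ from $\G_i^0$ we have $\eta*\mathbf 1_{E_i^0}=\mathbf 1_{E_i^0}$. In $B_1(X)$ the two sets differ only in a slab of width $C\e$, and each segment crossing this slab in the $\zeta$-direction meets $\G_i^0$. This proves the first claim.
\end{proof}

\subsection{Solution operators}
Let $E$ be a $\delta$-smoothing of $E^0$ at scale $r$, with $\delta\geq\e$. Set $\Omega:=E_2\cap[y>-1]$, $\sigma:=k/\mu_\pm$ in $\Omega_\pm$, and $\Sigma:=[\dist(\cdot,\G^0)\leq r/2]$. For a vector field $F\in L^2(\Omega)$ let $\cR F:=\nabla z$, where $z\in H_0^1(\Omega)$ is the weak solution of
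\begin{equation}\label{eq:div}
\dv(\sigma\nabla z+F)=0.
\end{equation}
Given a function $q$ on $\G$, let $U[q,b]$ be the function $u$ which is harmonic in $\Omega_\pm$, has continuous flux $\sigma\p_\nu u$ across $\G_1$, and satisfies
\[
u_--u_+=q\ \text{ on }\G_1,\qquad u_+=q\ \text{ on }\G_2,\qquad u_-=b\ \text{ on }\G_{-1}.
\]
We define $\cG q:=\sigma\p_\nu U[q,0]$ on $\G$. Further, let $|D|:=(-\Delta_\xi)^{1/2}$ and
\[
(c_1,\gamma_1,\rho_1):=\Big(\frac{k}{\mu_++\mu_-},\gamma_w,\rho_--\rho_+\Big),\qquad(c_2,\gamma_2,\rho_2):=\Big(\frac k{\mu_+},\gamma_d,\rho_+\Big).
\]
We write $\gamma$ and $\rho$ for the functions equal to $\gamma_i$ and $\rho_i$ on the $i$-th interface. The next lemma is proved in the Appendix.

\begin{lemma}\label{L:ell}
Let $\delta$ be small and $X\in\G_i^0$.
\begin{itemize}
\item[$(a)$] If $F$ is supported in $\Sigma$, then $|\cR F|_{s,r}\leq C|F|_{s,r}$. Moreover,
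\[
|\nabla U[q,b]|_{s,r}\leq Cr^{-1}|q|_{s+1,r}+r^{-1}\|b\|_{H^{1/2}}.
\]
\item[$(b)$] If $4\leq N\leq1/\e$ and $q=0$ in $B_{Nr}(X)$, then
\[
|\cG q|_{s,r;B_r(X)}\leq CN^{-1/16}\lambda(X,r)\,r^{-1}|q|_{s+1,r}.
\]
\item[$(c)$] Let $N\geq1$ and $\tau>0$, and let $\delta$ be small in terms of $N$ and $\tau$. Use coordinates with origin $X$ whose $\zeta$-direction is within $\delta$ of $\nu(X,r)$. If $q$ is supported in $B_{Nr}(X)$, then, as functions of $\xi$,
\[
\big|\cG q-c_i|D|q\big|_{s,r;D_{Nr}}\leq\tau r^{-1}|q|_{s+1,r;\R^n}.
\]
\end{itemize}
\end{lemma}

\subsection{The reduced problem}
From now on $r:=t^{1/3}$, and the operators above are those of $E^r$. Let $\nu$ and $V_S$ be the normal and the normal velocity of $t\mapsto S^r$. A dot denotes the time derivative along the normal trajectories. By Lemma \ref{L:ref},
\begin{equation}\label{eq:geo}
r|\nabla_S\nu|_{j,r}+r^2|V_S|_{j,r}+r^3|\dot\nu|_{j,r}\leq C_j\e.
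\end{equation}
Fix $\chi\in C_c^\infty(-1/4,1/4)$ with $\chi=1$ near $0$. Given a function $w$ on $S^r$ for which $r^{-1}|w|_{s+3,r}$ is small, we use the Hanzawa transformation
\[
\Theta_w(Y+\zeta\nu(Y)):=Y+\big(\zeta+\chi(\zeta/r)w(Y)\big)\nu(Y),\qquad Y\in S^r,\ |\zeta|<r/4,
\]
extended by the identity. With $\kappa$ the curvature of $\Theta_w(S^r)$, put
\begin{gather*}
A_w:=\sigma\det(D\Theta_w)D\Theta_w^{-1}D\Theta_w^{-T},\qquad \mathsf n_w:=D\Theta_w^{-T}\nu,\\
q(w):=(g\rho y-\gamma\kappa)\circ\Theta_w.
\end{gather*}
Let $u$ be the potential of $\Theta_w(E^r)$ and $v:=u\circ\Theta_w$. Then $v-U[q(w),b]$ lies in $H_0^1(\Omega)$ and solves \eqref{eq:div} with $F=(A_w-\sigma)\nabla v$. The matrix $A_w-\sigma$ is small and supported in $\Sigma$. By Lemma \ref{L:ell} $(a)$ we may thus write
\begin{equation}\label{eq:neu}
\nabla v=\big(1-\cR(A_w-\sigma)\big)^{-1}\nabla U[q(w),b(t)],
\end{equation}
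the Neumann series being convergent with respect to $|\cdot|_{s,r}$. The vector $\mathsf n_w$ is normal to $\Theta_w(S^r)$, and $\mathsf n_w\cdot\nu=1$. The point $Y+w\nu$ moves with velocity $(V_S+\dot w)\nu+w\dot\nu$. Hence $E(t):=\Theta_{w(t)}(E^r)$ solves \eqref{eq:S} for $t>0$ exactly when
\begin{equation}\label{eq:EV}
\dot w=\Phi(t,w):=-V_S-w\,\dot\nu\cdot\mathsf n_w-\sigma\,\mathsf n_w\cdot D\Theta_w^{-T}\nabla v,
\end{equation}
with traces taken from inside $E_i^r$. We split off the principal part by setting
\[
Pw:=-\cG(\gamma\Delta_Sw),\qquad\Psi(t,w):=\Phi(t,w)+Pw.
\]

\begin{lemma}\label{L:non}
We have $|\Psi(t,0)|_{s,r}\leq C\e r^{-2}$. If $\delta$ is small and $|w|_{s+3,r},|\w w|_{s+3,r}\leq\delta r$, then
\[
|\Psi(t,w)-\Psi(t,\w w)|_{s,r}\leq C(\e+\delta)r^{-3}|w-\w w|_{s+3,r}.
\]
\end{lemma}
\begin{proof}
The quantities $A_w$, $\mathsf n_w$, $D\Theta_w^{-T}$ are analytic functions of $(w/r,\nabla_Sw)$, and $r\kappa\circ\Theta_w$ is an analytic function of $(w/r,\nabla_Sw,r\nabla_S^2w)$. By \eqref{eq:geo} the coefficients are bounded in every rescaled $C^j$-norm. Since $\lambda\leq1$, a weighted norm dominates the unweighted one, and in a product only one factor needs to carry the weight. The gravity term has norm at most $C_Rr^{-1/16}\leq\e/r$. Therefore
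\[
|q(0)|_{s+1,r}\leq C\e/r,\qquad |q(w)|_{s+1,r}\leq C/r
\]
on a complex ball $|w|_{s+3,r}<\delta_0r$ with $\delta_0=1/C$. By \eqref{eq:neu} and Lemma \ref{L:ell} $(a)$, $\Phi(t,\cdot)$ is holomorphic on this ball, with $|\Phi(t,w)|_{s,r}\leq Cr^{-2}$. Moreover $|\nabla U[q(0),b]|_{s,r}\leq C\e r^{-2}$, which together with \eqref{eq:geo} proves the first claim.

Apart from $-\cG(\p q(0)w)$, each term of $\p_w\Phi(t,0)w$ contains one of the small factors $\dot\nu$ and $\nabla U[q(0),b]$. Since
\[
\p q(0)w=-\gamma(\Delta_Sw+|\nabla_S\nu|^2w)+g\rho\nu_yw,
\]
we obtain $|\p_w\Psi(t,0)w|_{s,r}\leq C\e r^{-3}|w|_{s+3,r}$. Cauchy's estimate bounds $\p_w^2\Psi$ by $Cr^{-4}$ on the ball of radius $\delta_0r/2$, and the second claim follows.
\end{proof}

Let $T\leq r_*^3$. We denote by $\Y_T$ the Banach space of continuous functions $F$ on $\{(t,Y):0<t\leq T,\ Y\in S^r\}$, and by $\X_T$ that of continuous functions $w$ with $\dot w\in\Y_T$, for which the respective norms
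\[
\|F\|_\Y:=\sup_{t}r^2|F(t)|_{s,r},\qquad\|w\|_\X:=\sup_tr^{-1}|w(t)|_{s+3,r}+\|\dot w\|_\Y
\]
are finite. By interpolation, these functions are continuous in $t>0$ with values in all H\"older spaces of lower order.

\begin{thm}\label{T:lin}
If $\theta$ and $\e$ are small, then $w\mapsto\dot w+Pw$ is an isomorphism from $\X_T$ onto $\Y_T$, and its inverse has norm at most $C$.
\end{thm}
\begin{proof}
\emph{Step 1: the model equation.} Let $a:=c_i\gamma_i$ and $K\geq32$. Suppose that $\w w$ has compact support in $\xi$ and solves $\p_t\w w+a|D|^3\w w=\w F$ on $[K^{-3},1]\times\R^n$. We claim that, with $C$ independent of $K$,
\begin{equation}\label{eq:model}
\begin{aligned}
|\w w(1)|_{s+3,1;D_1}\leq C\Big(&\|\w w(K^{-3})\|_\infty+\sup_tr^2|\w F(t)|_{s,r;D_{K/4}}\\
&+K^{-3}\sup_tr^2\|\w F(t)\|_\infty\Big).
\end{aligned}
\end{equation}
The kernel $\cK_t$ of $e^{-ta|D|^3}$ and its Littlewood--Paley pieces $\Delta_m\cK_t$, $m\geq1$, satisfy the standard bounds
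\begin{equation}\label{eq:ker}
|\nabla^j\cK_t(\xi)|\leq C_jt\,(t^{1/3}+|\xi|)^{-n-3-j},\qquad\|\Delta_m\cK_t\|_{L^1}\leq Ce^{-t8^m/C}.
\end{equation}
In Duhamel's formula, split $\w F$ by a cut-off function which is supported in $D_{K/4}$ and equals $1$ on $D_{K/8}$. As $t^{-2/3}$ is integrable, the first bound in \eqref{eq:ker} controls all derivatives of the contributions of the initial value, of the outer part, and of the inner part for $t\leq1/2$. By the second bound, the inner part for $t\geq1/2$ gains three derivatives in the H\"older scale. This proves \eqref{eq:model}.

\emph{Step 2: the a priori estimate.} Let $w\in\X_T$ and $F:=\dot w+Pw$. Fix $X\in\G_i^0$ and $t_0\leq T$. We rescale lengths by $t_0^{1/3}$ and time by $t_0$, which preserves the norms, so that $t_0=1$. Put $\lambda_0:=\lambda(X,1)$ and assume $(4K)^\theta\leq2$. Then $\lambda(X',r)\leq8\lambda_0$ for $X'\in\G^0\cap B_{4K}(X)$ and $1/K\leq r\leq1$.

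By Lemma \ref{L:ref}, for these $r$ the surfaces $S^r\cap B_{4K}(X)$ are graphs in the coordinates at $(X,1)$, with norms and velocities at most $C_K\e$. Let $\chi_K(\xi)$ be a cut-off function at scale $K$, supported in $D_K$ and equal to $1$ on $D_{K/2}$. We regard $\w w:=\chi_Kw$ as a function both on $S^r$ and on $\R^n$, and we define $\w F$ as in Step 1. If $C_K\e\leq1$, then
\[
\|\w w(K^{-3})\|_\infty\leq CK^{-1}\lambda_0\|w\|_\X,\qquad r^2\|\w F(t)\|_\infty\leq C\lambda_0\|w\|_\X.
\]
On $D_{K/4}$ we have
\[
\w F=F+(\p_t\w w-\dot w)+(a|D|^3\w w-P\w w)-P(w-\w w).
\]
We estimate these terms in the norm $r^2|\cdot|_{s,r;D_{K/4}}$. The first is at most $C\lambda_0\|F\|_\Y$. The second is a first order derivative of $w$ times the $\xi$-velocity of the normal trajectories, so it is at most $C_K\e\lambda_0\|w\|_\X$. The coefficients of $\Delta_S-\Delta_\xi$ are bounded by $C_K\e$. Hence Lemma \ref{L:ell} $(c)$, with $N=2K^2$ and $\delta=C_K\e$, bounds the third term by $o(1)\lambda_0\|w\|_\X$. Here $o(1)\to0$ as $\e\to0$ for fixed $K$, uniformly in all other data. Finally, Lemma \ref{L:ell} $(b)$ with $N=K/8$, applied at the points of $\G^0\cap B_{K/4+2}(X)$, bounds the last term by $CK^{-1/16}\lambda_0\|w\|_\X$.

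Insert these bounds into \eqref{eq:model}, divide by $\lambda_0$, and take the supremum over $X$ and $t_0$. Estimating $\dot w=F-Pw$ by Lemma \ref{L:ell} $(a)$, we get
\[
\|w\|_\X\leq C\|F\|_\Y+\big(CK^{-1/16}+o(1)\big)\|w\|_\X.
\]
We choose first $K$, then $\theta$, and then $\e$, and absorb the last term.

\emph{Step 3: surjectivity.} Let $F$ be smooth and zero for $t\leq t_1$, where $t_1>0$. On $[t_1,T]$ the normal trajectories identify the surfaces $S^r$ with a fixed closed manifold. Dirichlet--Neumann operators of smooth domains are classical pseudodifferential operators whose principal symbol is the length of the covector \cite[Chapter 7]{Ta}. So $P$ is a smooth family of third order operators with positive principal symbol. By G\aa rding's inequality and the energy method, $\dot w+Pw=F$ has a smooth solution which vanishes for $t\leq t_1$; see also \cite[Chapter III]{Tr}.

Cutting off in time and mollifying, we write a general $F\in\Y_T$ as a locally uniform limit of such functions $F_j$ with $\|F_j\|_\Y\leq C\|F\|_\Y$. By Step 2 the corresponding solutions are bounded in $\X_T$. The Arzel\`a--Ascoli theorem gives a limit $w\in\X_T$ with $\dot w+Pw=F$.
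\end{proof}

\begin{lemma}\label{L:fix}
Let $T\leq r_*^3$.
\begin{itemize}
\item[$(a)$] If $s>1$, then \eqref{eq:S} has a classical solution on $[0,T]$ such that each $E(t)$, $t>0$, is a $C\e$-smoothing of $E^0$ at scale $t^{1/3}$.
\item[$(b)$] Let $s=1/2$ and $\lambda=1$. There is $\delta_1>0$, independent of $\e$ and $R$, such that at most one classical solution on $[0,T]$ consists of $\delta_1$-smoothings of $E^0$ at the scales $t^{1/3}$.
\end{itemize}
\end{lemma}
\begin{proof}
Write \eqref{eq:EV} as $\dot w+Pw=\Psi(t,w)$. By Lemma \ref{L:non} and Theorem \ref{T:lin}, this is a fixed point equation for a contraction of a ball in $\X_T$ whose radius is independent of $\e$ and $R$. The fixed point satisfies $\|w\|_\X\leq C\e$. Together with Lemma \ref{L:ref} this gives $(a)$.

A solution as in $(b)$ has, by \eqref{eq:sm} and the implicit function theorem, the form $\Theta_{w(t)}(E^r)$ with $|w(t)|_{s+3,r}\leq C(\delta_1+\e)r$. The function $w$ solves \eqref{eq:EV}, so that $\|w\|_\X\leq C(\delta_1+\e)$. It is therefore the fixed point if $\delta_1$ is small.
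\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
We take $\lambda=1$ and use Lemma \ref{L:fix} $(a)$ with $s=3/2$. Choose $\e_1$ so small that both parts of that lemma apply with $\e=\e_1$, and that the multiples of $\e_1$ below are less than $\delta_1$.

A $C\e$-smoothing of an $(\e,R)$-flat configuration is $(C'\e,R/2)$-flat. For radii below $r$ this follows from \eqref{eq:sm}, and for larger radii from the flatness of $E^0$. If $\e_0/\e_1$ is small, Lemma \ref{L:fix} $(a)$ thus provides a Reifenberg solution with the bounds in $(i)$.

Next, let $\w E$ be any classical solution and $t_1>0$. For every $\e$ the configuration $\w E(t_1)$ is $(\e,R'')$-flat with a suitable $R''$. For small $t$, the interfaces of $\w E(t_1+t)$ are bounded in $C^4$ and have moved by $O(t)$ in $C^1$. So $\w E(t_1+t)$ is a $\delta_1$-smoothing of $\w E(t_1)$ at scale $t^{1/3}$, with $s=1/2$. By Lemma \ref{L:fix} $(b)$ and connectedness, classical solutions which agree at a positive time agree at all later times. It also follows that $\w E(t_1+\cdot)$ is the solution which Lemma \ref{L:fix} $(a)$ produces from $\w E(t_1)$, for any $s>1$ and small $\e$. Since $R''$ is locally uniform in $t_1$, the interfaces are smooth. For the solutions in $(i)$, the resulting $C^m$-bounds on compact subsets of $(0,T]$ are independent of $E^0$.

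Now let $\w E$ be a Reifenberg solution starting from $E^0$. For small $t_1$ the configurations $\w E(t_1)$ are $(\e_1,R')$-flat with the same $R'$. Hence there is $T'>0$, independent of $t_1$, such that $\w E(t)$ is a $C\e_1$-smoothing of $\w E(t_1)$ at scale $(t-t_1)^{1/3}$ for $t_1<t\leq T'$. Fix $t$ and let $t_1\to0$. Then $\w E(t_1)$ and $E^0$ agree outside shrinking neighbourhoods of $\G^0$. At this fixed scale their vectors in \eqref{eq:flat} eventually differ by at most $C\e_1$. So $\w E(t)$ is a $C'\e_1$-smoothing of $E^0$ at scale $t^{1/3}$. Lemma \ref{L:fix} $(b)$ and the previous paragraph give $(ii)$.

In the situation of $(iii)$, the local graph functions and their time derivatives are bounded in every $C^m$, locally uniformly in $t>0$. Each subsequence therefore has a further subsequence along which the interfaces, and with them the potentials, converge. The limit is a classical solution. As above, it consists of $C\e_0$-smoothings of $E^0$, so it is the solution from $(i)$.
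\end{proof}

\section{Graphs in critical spaces}

This section contains the proof of Theorem \ref{T:2}. Let $Z_0\in\U$ satisfy $[Z_0]_{R_0}\leq\e$ for some $R_0\leq1$, and let $\varphi$ stand for $f_0$ or $1+h_0$. Let $\varphi_\ell$ be its mollification at scale $\ell\leq R_0$ with an even kernel supported in the unit ball. By evenness, $|\varphi_\ell-\varphi|\leq\e\ell$ and $|\nabla^2\varphi_\ell|\leq C\e/\ell$. For $\alpha(x,\ell):=\nabla\varphi_\ell(x)$ this gives
\begin{equation}\label{eq:Z1}
|\varphi(x+z)-\varphi(x)-\alpha(x,\ell)\cdot z|\leq C\e\ell,\qquad|z|\leq\ell.
\end{equation}
Thus $\alpha$ changes by at most $C\e$ when $\ell$ is halved or $x$ is moved by $\ell$. Consequently,
\begin{equation}\label{eq:Z2}
|\alpha(x,\ell)-\alpha(x',\ell')|\leq C\e(1+\log N)
\end{equation}
for $|x-x'|\leq\min\{N\ell,R_0\}$ and $\ell/N\leq\ell'\leq\min\{N\ell,R_0\}$. We set $\Lambda:=(1+|\alpha|^2)^{1/2}$.

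\begin{lemma}\label{L:Z}
Let $m=1$, or let $m=2$ and $n=1$. If $\e$ is small, then $Z_0$ satisfies the assumptions of Section 3, with $s=3/2$, with $C\e$ in place of $\e$, and with
\[
\lambda(X,\ell):=\Lambda(x,\ell)^{-m},\qquad X=(x,\varphi(x)).
\]
The vertical component of $\nu(X,\ell)$ is comparable to $1/\Lambda(x,\ell)$. The radius $R$ depends only on $R_0$, a bound for $\|Z_0\|_\infty$, and a lower bound for the distances between $\G_{-1},\G_1^0,\G_2^0$.
\end{lemma}
\begin{proof}
For small $\e$ we have $1+C\e(1+\log N)\leq2N^{\theta/2}$ for all $N\geq1$. Also, $\Lambda(x,R)$ grows at most logarithmically as $R\to0$. So \eqref{eq:Z2} implies \eqref{eq:W} for small $R$. If $m=1$ we take $\nu(X,\ell):=(-\alpha,1)/\Lambda$. The vertical deviation $C\e\ell$ in \eqref{eq:Z1} then corresponds to a normal deviation $C\e\ell/\Lambda$.

Let $m=2$ and $n=1$. We may assume that $\Lambda:=\Lambda(x,\ell)>4$. Put $\ell':=4\ell/\Lambda$ and use the line through $X$ with slope $\alpha':=\alpha(x,\ell')$. Let $\ell'\leq|z|\leq\ell$. By \eqref{eq:Z1} and \eqref{eq:Z2}, both $\alpha'$ and $(\varphi(x+z)-\varphi(x))/z$ are within $C\e(1+\log\Lambda)$ of $\alpha(x,\ell)$. They have therefore the same sign, and moduli between $\Lambda/2$ and $2\Lambda$. For these $z$ the line and the graph pass $B_\ell(X)$ on the same side. For $|z|\leq\ell'$ their vertical distance is at most $C\e\ell'$, which gives a normal deviation $C\e\ell/\Lambda^2$.
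\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
For small $\e$, Lemma \ref{L:Z} shows that $Z_0$ is $(\e_0,R)$-flat. Lemma \ref{L:fix} $(a)$, with the weight $\lambda$, yields a Reifenberg solution, which must be that of Theorem \ref{T:1}. Let $X=(x,\varphi(x))$ and $\Lambda=\Lambda(x,r)$. By \eqref{eq:sm}, the normal of $\G(t)$ differs in $B_{4r}(X)$ from $\nu(X,r)$ by at most $C\e\Lambda^{-m}$. Its vertical component is thus positive and comparable to $1/\Lambda$. Hence each vertical line leaves $E_i(t)$ exactly once, and $\G_i(t)$ is the graph of a smooth function $\varphi(t,\cdot)$. The bounds for the height and the curvature in \eqref{eq:sm} give
\begin{equation}\label{eq:Z3}
|\varphi(t,x)-\varphi(x)|\leq C\e r\Lambda^{1-m},\qquad|\nabla^2\varphi(t,x)|\leq C\e r^{-1}\Lambda^{3-m}.
\end{equation}
This proves $(i)$.

To prove $(ii)$, fix $Z_*\in\U\cap\E$. For each small $\e$, the above applies with the same $R_0$, $R$, and existence time to all $Z_0$ in a neighbourhood $\cO_\e$ of $Z_*$ in $\E$. We claim that, after shrinking $\cO_\e$, there is $T_\e>0$ with
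\begin{equation}\label{eq:Z4}
\|Z(t)-Z_0\|_\E\leq C_{Z_*}\e\qquad\text{for }Z_0\in\cO_\e\text{ and }t\leq T_\e.
\end{equation}
In the case of $C^1$ take $m=1$. Then $\Lambda\leq C_{Z_*}$, so that $|\nabla\varphi(t,x)-\alpha(x,r)|\leq C_{Z_*}\e$. Since $\alpha(\cdot,r)$ is a mollification of $\nabla\varphi$, \eqref{eq:Z4} follows.

In the case of $h_*^1(\s)$ take $m=2$, and consider the second difference of $\varphi(t)-\varphi$ at $x$ with step $z$. On $[x-r,x+r]$ the function $\Lambda(\cdot,r)$ is comparable to $\Lambda=\Lambda(x,r)$. If $|z|\leq r/\Lambda$, the second estimate in \eqref{eq:Z3} bounds the difference by $C\e\Lambda z^2/r+\e|z|$. The first estimate bounds it by $C\e r/\Lambda$ if $r/\Lambda\leq|z|\leq r$, and by $C\e r$ if $|z|\geq r$. In each case it is at most $C\e|z|$, which proves \eqref{eq:Z4}.

Let $\cO$ and $T$ correspond to one fixed small $\e$, and apply \eqref{eq:Z4} around an arbitrary point of $\cO$, now with $\e\to0$. This shows that $Z\in C([0,T],\E)$. Together with Theorem \ref{T:1} $(iii)$ on $[T_\e,T]$, it also gives the continuity of $Z_0\mapsto Z$. Finally, $[\,\cdot\,]_{R_0}$ tends to zero with $R_0$ uniformly on compact subsets of $\E$. By Lemma \ref{L:Z}, every classical solution in $C([0,T],\U\cap\E)$ is therefore a Reifenberg solution, and uniqueness follows.
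\end{proof}

\section{Overturning interfaces}

We now prove Theorem \ref{T:3}. The reason for overturning is that $\cK_t$ changes sign, so that the tangent overshoots near a corner. Without surface tension, the turning of smooth interfaces after a positive time was established in \cite{CCFGL}.

Let $n=1$. Given $\e>0$, fix a function $\phi_\e$ with support in $(-1,1)$ and $|\phi_\e|\leq1/2$, which is smooth away from $0$ and whose graph near the origin is
\[
x=\e y_++\e^2y,\qquad y_+:=\max\{y,0\}.
\]
For $0<\tau\leq1$ let $f_0:=\tau\phi_\e(\cdot/\tau)$, extended periodically. Then $(f_0,0)$ is $(C\e,R)$-flat for some $R=R(\e,\tau)$, with $\nu(X,\ell)=(-1,0)$ for $X$ near the origin. We claim that, if $\e$ is small enough, then for each $\tau$ the interface $\G_1(t)$ is overturned at all small positive times. This implies $(i)$.

Suppose not. Then there are $\e_j\to0$, $\tau_j$, and times $t_j=r_j^3>0$ at which the interfaces are not overturned. We may take $r_j\leq\e_j^2$ as small as we wish. Rescale lengths by $r_j$ and time by $t_j$. By Lemma \ref{L:fix} $(a)$, with $s=3/2$ and $\lambda=1$, the rescaled interfaces have the form $x=\e_j\psi_j(t,y)$, $0<t\leq1$, in balls which exhaust $\R^2$. There
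\[
|\psi_j-y_+-\e_jy|\leq Ct^{1/3},\qquad|\p_y\psi_j|\leq C,
\]
and $t^{1/3}\p_y^2\psi_j$ is bounded in the $C^{s+1}$-norm at scale $t^{1/3}$. On both interfaces, $t^{1/3}\kappa/\e_j$ obeys the same bound everywhere.

We apply Lemma \ref{L:ell} to the configurations $E(t)$ themselves. By part $(a)$, in the rescaled variables,
\[
V=\cG(\gamma\kappa)+O(r_j)
\]
locally uniformly in $t>0$, the error being due to gravity and $b$. In particular, $\p_t\psi_j$ is locally bounded. A subsequence of $(\psi_j)$ thus converges locally uniformly, together with four $y$-derivatives, to a function $\psi$. As $E_1(t)$ is locally the set $[x>\e_j\psi_j]$, we have
\[
V=-\frac{\e_j\p_t\psi_j}{(1+\e_j^2(\p_y\psi_j)^2)^{1/2}},\qquad\kappa=-\frac{\e_j\p_y^2\psi_j}{(1+\e_j^2(\p_y\psi_j)^2)^{3/2}}.
\]
Split $\kappa/\e_j$ by a cut-off function at distance $N$ from the origin. Apply Lemma \ref{L:ell} $(c)$ to the inner part and $(b)$ to the outer part. Letting first $j\to\infty$ and then $N\to\infty$, we find
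\[
\p_t\psi=a|D|\p_y^2\psi,\qquad|\psi-y_+|\leq Ct^{1/3},\qquad a:=c_1\gamma_1.
\]
The function $\psi-\cK_t*y_+$ is a bounded solution of this equation which tends to zero uniformly as $t\to0$. Hence it vanishes, and
\[
\p_y\psi(1,-y)=I(y):=\int_y^\infty\cK_1(z)\,dz.
\]
We have $I(0)=1/2$. By \eqref{eq:ker}, $y^2\cK_1$ is integrable, and the second derivative of $e^{-a|\xi|^3}$ vanishes at $0$. Therefore
\[
2\int_0^\infty yI(y)\,dy=\int_0^\infty y^2\cK_1(y)\,dy=0.
\]
So $I$ takes negative values, and so does $\p_y\psi_j(1,\cdot)$ for large $j$. The normal is a positive multiple of $(-1,\e_j\p_y\psi_j)$, and we have reached a contradiction.

For $(ii)$ fix such an $\e$ and take $\tau=1/j$. Small mollifications of $f_0$ are $(C\e,R)$-flat with a common $R$. Indeed, near the corner their tangents are within an angle $2\e$ of the vertical, and elsewhere they converge in $C^2$. Choose $t_j\leq1/j$ in their common interval of existence such that the solution starting from $(f_0,0)$ is overturned at $t_j$. By Theorem \ref{T:1} $(iii)$ the same holds for a sufficiently fine mollification $f_j$. The sequence $(f_j)$ tends to zero uniformly and is bounded in $W^2_1(\s)$, hence in $C^1(\s)$ and in $B^{1+1/p}_{p,\infty}(\s)$. Interpolation completes the proof of Theorem \ref{T:3}.\qed

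\section{Appendix}

It remains to prove Lemma \ref{L:ell}. We use the local Schauder estimate for Dirichlet and transmission problems \cite{ADN,XB} in the following form. Let $z\in H^1$ solve \eqref{eq:div} in $\Omega\cap B_{2r}(X)$, $X\in\G^0$, with $z=0$ on $\G_2$, where the interface is as in \eqref{eq:sm}. Then
\begin{equation}\label{eq:Sch}
|\nabla z|_{s,r;B_r(X)}\leq C\big(\langle\nabla z\rangle_{2r}+|F|_{s,r;B_{2r}(X)}\big),
\end{equation}
where
\[
\langle F\rangle_\ell^2:=\ell^{-n-1}\int_{\Omega\cap B_\ell(X)}|F|^2.
\]

\subsection{A Morrey estimate}
Let $z$ solve \eqref{eq:div} in $\Omega\cap B_{R/2}(X)$ and vanish on $\G_2$. We extend it by zero across $\G_2$. For $r\leq\ell\leq R/2$, the set $E_i$ differs in $B_\ell(X)$ from a half-space only within a slab of width $C\delta\ell$. We claim that there is $C_0$ such that, for each $\tau\in(0,1/4)$ and for $\delta$ small in terms of $\tau$,
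\begin{equation}\label{eq:step}
\langle\nabla z\rangle_{\tau\ell}\leq C_0\langle\nabla z\rangle_\ell+C_\tau\langle F\rangle_\ell.
\end{equation}
Subtracting the solution of \eqref{eq:div} in $H_0^1(\Omega\cap B_\ell(X))$, we may assume $F=0$. Scale to $\ell=1$ and consider a sequence with $\delta_j\to0$ and $\langle\nabla z_j\rangle_1=1$. If $i=1$ we normalise $z_j$ to have mean zero. If $i=2$, then $z_j$ vanishes on a fixed portion of $B_1$.

By Poincar\'e's inequality a subsequence converges, weakly in $H^1(B_1)$ and strongly in $L^2(B_1)$, to a solution $z_\infty$ of the transmission or Dirichlet problem with a planar interface. Its Lipschitz constant in $B_{1/2}$ is at most $C$, and $z_\infty(X)=0$ if $i=2$. Caccioppoli's inequality gives
\[
\limsup_{j\to\infty}\langle\nabla z_j\rangle_\tau\leq C\tau^{-1}\langle z_\infty-z_\infty(X)\rangle_{2\tau}\leq C,
\]
with $C$ independent of $\tau$. This proves \eqref{eq:step} by contradiction.

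Fix $\tau$ with $C_0\tau^{1/4}\leq1/2$. Multiply \eqref{eq:step} by $(\tau\ell)^{1/4}$, iterate from $\ell=R/2$ down to the scale $r$, and use \eqref{eq:Sch}. We obtain
\begin{equation}\label{eq:Mor}
\begin{aligned}
|\nabla z|_{s,r;B_r(X)}\leq{}&C|F|_{s,r;B_{2r}(X)}+C\sup_{r\leq\ell\leq R/2}(\ell/r)^{1/4}\langle F\rangle_\ell\\
&+C_Rr^{-1/4}\|\nabla z\|_{L^2}.
\end{aligned}
\end{equation}

\subsection{Proof of $(a)$ and $(b)$}
If $\e\leq\tau<1$, then by \eqref{eq:flat} the set $\G^0\cap B_\ell(X)$ is covered by $C\tau^{-n}$ balls of radius $\tau\ell$ centred on $\G^0$. Fix $\tau$ with $C\leq\tau^{-1/4}$ and iterate. This gives a cover by $C(\ell/r)^{n+1/4}$ balls of radius $r$. Hence
\[
|\Sigma\cap B_\ell(X)|\leq C\ell^{n+1}(r/\ell)^{3/4}\quad\text{for }r\leq\ell\leq R/2,\qquad|\Sigma|\leq C_Rr^{3/4}.
\]
Let $F$ be supported in $\Sigma$ and $\nabla z=\cR F$. By \eqref{eq:W} and $\theta\leq1/16$,
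\[
(\ell/r)^{1/4}\langle F\rangle_\ell\leq C(\ell/r)^{-1/16}\lambda(X,r)|F|_{s,r}.
\]
The energy estimate $\|\nabla z\|_{L^2}\leq C\|F\|_{L^2}$ bounds the last term of \eqref{eq:Mor} by $C_Rr^{1/8}|F|_{s,r}$. For small $r$ this is at most $\e\lambda(X,r)|F|_{s,r}$, and the estimate for $\cR$ follows.

Given $q$, set $\w q(Y+\zeta\nu(Y)):=\chi(\zeta/r)q(Y)$ for $Y\in\G$ and $-r/4<\zeta<0$, and $\w q:=0$ elsewhere. Then
\[
\nabla U[q,0]=\nabla\w q+\cR(\sigma\nabla\w q),\qquad|\nabla\w q|_{s,r}\leq Cr^{-1}|q|_{s+1,r}.
\]
For $z=U[0,b]$ we use \eqref{eq:Mor} with $F=0$ and $\|\nabla z\|_{L^2}\leq C_R\|b\|_{H^{1/2}}$. This gives $|\nabla z|_{s,r}\leq C_Rr^{-5/16}\|b\|_{H^{1/2}}$ and completes the proof of $(a)$.

In the situation of $(b)$, $F=\sigma\nabla\w q$ vanishes in $B_{Nr/2}(X)$. So the first term in \eqref{eq:Mor} is zero, and only radii $\ell\geq Nr/2$ contribute to the second. Since $\e\leq N^{-1/16}$, assertion $(b)$ follows.

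\subsection{Proof of $(c)$}
Scale to $r=1$ and $\|q\|_{C^{s+1}(\R^n)}=1$, and let $M\geq8N$. If $\delta$ is small, $\G_i\cap B_{3M}$ is the graph of a function $\psi$ with $\|\psi\|_{C^{s+3}}\leq C_M\delta$. The solution for the planar interface $[\zeta=0]$ is
\[
v^0:=\mp\frac{\mu_\pm}{\mu_++\mu_-}e^{-|\zeta||D|}q\quad\text{for }\pm\zeta>0
\]
if $i=1$, and $v^0:=e^{\zeta|D|}q$ for $\zeta<0$ if $i=2$. Its flux on $[\zeta=0]$ is $c_i|D|q$. The gradient of $v^0$ is bounded by $C_N$ in $L^2$ and, on each side, in $C^s$. From the Poisson kernel we also have $|v^0|+|Y||\nabla v^0|\leq C_N|Y|^{-n}$ for $|Y|\geq2N$.

Let $\chi_M$ be a cut-off function at scale $M$, supported in $B_{2M}$ and equal to $1$ on $B_M$. Let $\varphi\in H^1(B_{2M})$. If $i=1$, let $\overline\varphi$ be its mean. If $i=2$, assume that $\varphi=0$ for $\zeta>0$ and set $\overline\varphi:=0$. Testing the planar problem with $\chi_M(\varphi-\overline\varphi)$ gives
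\[
\int\sigma\nabla(\chi_Mv^0)\cdot\nabla\varphi=\int\sigma\big(v^0\nabla\varphi-(\varphi-\overline\varphi)\nabla v^0\big)\cdot\nabla\chi_M.
\]
By Poincar\'e's inequality the right-hand side has modulus at most $C_NM^{-(n+1)/2}\|\nabla\varphi\|_{L^2}$.

Now put $\w v(\xi,\zeta):=(\chi_Mv^0)(\xi,\zeta-\psi(\xi))$. Then $z:=U[q,0]-\w v$ belongs to $H_0^1(\Omega)$, and $\int\sigma|\nabla z|^2=-\int\sigma\nabla\w v\cdot\nabla z$. The change of variables perturbs the coefficients by at most $C_M\delta$, so that
\[
\|\nabla z\|_{L^2}\leq C_N\big(M^{-(n+1)/2}+C_M\delta\big).
\]
For the same reason, $z$ solves \eqref{eq:div} in $\Omega\cap B_{6N}$ with a field $F$ whose $C^s$-norm is at most $C_NC_M\delta$. By \eqref{eq:Sch}, the last estimate also holds for $|\nabla z|_{s,1;B_r(X')}$, for all $X'\in\G^0\cap B_{3N}$. Taking the flux on $\G_i$, we conclude that
\[
\big|\cG q-c_i|D|q\big|_{s,1;D_N}\leq C_N\big(M^{-(n+1)/2}+C_M\delta\big).
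\]
Choosing first $M$ large and then $\delta$ small proves $(c)$.\qed

\end{document}
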